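\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbf M}
\newcommand{\Ha}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title[Maximally complex cycles which do not bound]
{Maximally complex integral cycles which bound no holomorphic chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $1\le p<n$ and $m\ge2$ there is an integral $(2p-1)$-cycle
in $\C^n$, with compact rectifiable support of finite measure, whose $k$-th
multiple bounds a positive holomorphic chain if $m$ divides $k$, and bounds no
holomorphic chain otherwise. As a consequence, the theorems of Harvey--Lawson
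and of Alexander--Wermer do not extend to integral currents.
\end{abstract}
\maketitle

\section{Introduction}

By the theorem of Harvey and Lawson \cite{HL75}, a compact oriented smooth
submanifold of $\C^n$ of dimension $2p-1$ bounds a holomorphic $p$-chain if and
only if it is maximally complex (for $p\ge2$) or satisfies the moment condition
(for $p=1$). Alexander and Wermer \cite{AW00} proved that it bounds a positive
chain if and only if it has non-negative linking number with every algebraic
variety of codimension $p$ which avoids it. Both statements make sense for an
arbitrary integral cycle with compact support. This is the class of boundaries
for which the Plateau problem is solved in geometric measure theory, and one
would like to know whether the two theorems hold there.

The case of currents without boundary suggests that they do. King \cite{K71}
showed that a closed, positive, rectifiable current of bidimension $(p,p)$ is a
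holomorphic chain. Harvey and Shiffman \cite{HS74} replaced positivity by the
hypothesis that the support has zero $(2p+1)$-dimensional measure, and Alexander
\cite{A97} proved their conjecture that no hypothesis on the support is needed.
In the boundary problem, too, the regularity has been lowered a long way. A closed
singular set of measure zero is allowed in \cite{HL75} and, for the linking
criterion on curves, in \cite{HL06}. Lawrence \cite{L95} treated closed
rectifiable curves. The most general result that we know is due to Dinh
\cite{D98}: the Harvey--Lawson theorem holds for an integral cycle whose support
is rectifiable, has finite $(2p-1)$-dimensional measure, and has a
$(2p-1)$-plane as its tangent cone at almost every point. The last condition
refers to the ordinary tangent cone, whereas rectifiability only provides
approximate tangent planes. Without it the approach through polynomial hulls
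breaks down, since the hull of a compact set of finite length need not be
analytic (Alexander \cite{A86}). That example does not decide the question for
cycles.

We answer the question in the negative, for both theorems and in every dimension.
For each $m\ge2$ we find an integral cycle $\Gamma$ such that $m\Gamma$ bounds a
positive holomorphic chain, so that $\Gamma$ satisfies all the necessary
conditions above, while $\Gamma,2\Gamma,\dots,(m-1)\Gamma$ bound no rectifiable
current with complex tangent planes. We also find a cycle satisfying the same
conditions of which no non-zero multiple bounds. The supports are rectifiable and
of finite measure. Thus the condition on tangent cones cannot be dropped from
Dinh's theorem.

The obstruction is one of divisibility. We construct a positive integral current
$S$, with compact support and complex tangent planes, whose boundary is divisible
by $m$ although $S$ itself is not. By Alexander's theorem, $S/m$ is the only
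candidate for a holomorphic chain bounded by $\partial S/m$, and its
multiplicities are not integers. Dividing the boundary of a cycle modulo $m$ is
the device by which L.~C.~Young \cite{Y63}, and later Morgan \cite{M84} and White
\cite{W84}, found curves whose multiples span unexpectedly small area. The
difficulty here is to make the cycle complex, in spite of the identity principle
and of the maximum principle. Series of simple fractions, of the kind introduced
by Wolff \cite{W21} and Denjoy \cite{D24}, join two nearby complex curves at the
price of infinitely many small holes. An explicit rational curve then shows that,
modulo $m$, each hole can be exchanged for holes of much smaller total size.
Repeating the exchange removes them all.

\section{Complex cycles modulo $m$ and the boundary problem}

Our reference for currents is \cite{F69}. Rectifiable currents have integer
multiplicities, $\partial$ is the boundary operator, $\M$ is the mass and $\Ha^d$
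is the Hausdorff measure. An \emph{integral cycle} is a rectifiable current with
compact support and zero boundary. We call a set \emph{$d$-rectifiable} if it is
covered, up to an $\Ha^d$-null set, by countably many Lipschitz images of subsets
of $\R^d$.

A locally rectifiable current $T$ of dimension $2p$ has bidimension $(p,p)$
exactly when almost all of its approximate tangent planes are complex. Giving
these planes their complex orientation, we describe $T$ by an integer valued
multiplicity $\theta_T$. It is defined $\Ha^{2p}$-almost everywhere and is
additive in $T$, and $T$ is positive when $\theta_T\ge0$. Positivity and
bidimension are preserved by direct images under holomorphic maps. A
\emph{holomorphic $p$-chain} in an open set is a locally finite integer
combination of irreducible subvarieties of dimension $p$. An integral
$(2p-1)$-cycle $\Gamma$ in $\C^n$ \emph{bounds a holomorphic chain} if there is a
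holomorphic $p$-chain in $\C^n\setminus\spt\Gamma$, with finite mass and bounded
support, whose extension by zero $T$ satisfies $\partial T=\Gamma$. Such a $T$ is
rectifiable and of bidimension $(p,p)$.

The cycle $\Gamma$ is \emph{maximally complex} if it annihilates the forms of
bidegree $(r,s)$ with $|r-s|>1$. It satisfies the \emph{moment condition} if it
annihilates the $\bar\partial$-closed $(p,p-1)$-forms on $\C^n$. It satisfies the
\emph{linking condition} if its linking number with every algebraic variety $Z$
of pure codimension $p$, disjoint from $\spt\Gamma$, is non-negative. All three
conditions hold if $\Gamma=\partial V$ for a positive current $V$ of bidimension
$(p,p)$ with compact support. For the first two, this is seen by comparing
bidegrees. For the third, the linking number is the value of $V$ on a
mollification of the current $[Z]$ which vanishes near $\spt\Gamma$, and this
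mollification is a strongly positive form.

We shall use the following structure theorem \cite{K71,HS74,A97}.

\begin{Pro}[King, Harvey--Shiffman, Alexander]\label{structure}
A locally rectifiable current $T$ of bidimension $(p,p)$ in an open subset of
$\C^n$, with $\partial T=0$, is a holomorphic $p$-chain.
\end{Pro}

In particular, for $p\ge1$ there is no such current with compact support other
than zero. Modulo $m$ the situation is different.

\begin{Thm}\label{modm}
Let $1\le p<n$ and $m\ge2$. There are an integral current $S$ with compact
support in $\C^n$ and an integral $(2p-1)$-cycle $\Gamma$ such that
\begin{enumerate}
\item[(a)] $S$ is positive of bidimension $(p,p)$, and $\partial S=m\Gamma$;
\item[(b)] $\theta_S=1$ on a set of positive $\Ha^{2p}$-measure;
\item[(c)] $\spt\Gamma$ is $(2p-1)$-rectifiable, $\Ha^{2p-1}(\spt\Gamma)<\infty$,
and $\Ha^{2p}(\spt S)<\infty$.
\end{enumerate}
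\end{Thm}

\begin{Rem}
The current $S$ is a non-zero cycle modulo $m$ with compact support, so it is not
congruent to a holomorphic chain. Thus Proposition~\ref{structure} fails modulo
$m$, even when the support has finite $\Ha^{2p}$-measure. Under that hypothesis
it remains true for real coefficients (Teh and Yang \cite{TY19}).
\end{Rem}

\begin{proof}
The main case is $p=1$, $n=2$, which occupies Steps 1--4. Let $(z,w)$ be the
coordinates of $\C^2$, let $A=\{\zeta\in\C:1<|\zeta|<2\}$, and let $\sigma$ be
the positively oriented unit circle. Our model of a hole is the image $\gamma$ of
$\sigma$ under $\zeta\mapsto(\zeta,1/\zeta)$. We use the same letter for a curve
and for its current of integration.

Let $U\subset\C$ be a bounded open set whose boundary is a finite or countable
union of smooth closed curves of finite total length, and let
$F:\overline U\to\C^2$ be Lipschitz, and holomorphic in $U$. We call $F_*[U]$ a
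\emph{sheet}, $F(\overline U)$ its \emph{image} and $F(\partial U)$ its
\emph{rim}. A sheet is a positive integral current of bidimension $(1,1)$, and
its boundary is supported in its rim. The next lemma joins two nearby holomorphic
maps. Its proof is given after that of the theorem.

\begin{Lem}\label{glue}
There is an absolute constant $C_0$ with the following property. Let $\rho>0$ and
$0<t<1$, and let $f,h:\{\frac12<|\zeta|<3\}\to\C^2$ be holomorphic, with
$|f|\le\rho$ and $|h|\le t^2\rho$. Put $W^-=f_*[A]$. Then there are a sheet
$W^+=(f+\chi h)_*[U]$, where $U\subset A$ and $\chi$ is a scalar function, and a
sequence of holomorphic maps $\Phi_j:\{(z,w):|z|<1/t\}\to\C^2$, such that
\begin{gather}
\partial(W^+-W^-)=f_*\sigma-(f+h)_*\sigma-\sum_j\Phi_{j*}\gamma,\label{g1}\\
\sum_j\Lip\Phi_j\le C_0t\rho.\label{g2}
\end{gather}
The images of $W^\pm$ lie in the ball of radius $C_0\rho$ about the origin, and
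each curve $\Phi_j(\gamma)$ lies in the rim of $W^+$.
\end{Lem}

\smallskip
\noindent\emph{Step 1: exchanging a hole for smaller ones.}
Consider the rational curve $X=(P,Q)$, where
\[
P(s)=s^m+\frac1s,\qquad Q(s)=-\frac1{sP'(s)}=\frac{s}{1-ms^{m+1}}.
\]
Its poles are $0$, $\infty$ and the $m+1$ roots $b$ of $mb^{m+1}=1$. In a
punctured neighborhood of each pole we choose a coordinate $u$ which tends to
$\infty$ at the pole: $u=P$ at $0$, $u=Q$ at $b$, and a branch of $P^{1/m}$ at
$\infty$. Since $PQ=(1+s^{m+1})/(1-ms^{m+1})$ and $P'(b)=0$, we have
\begin{equation}\label{ends}
X=\begin{cases}
(u,\,u^{-1})+O(|u|^{-2})&\text{at }0,\\
(P(b),\,u)+O(|u|^{-2})&\text{at }b,\\
(u^m,\,-\frac1m u^{-m})+O(|u|^{-2m})&\text{at }\infty.
\end{cases}
\end{equation}
Let $R$ be large, and put $R_0=R_b=R$ and $R_\infty=R^{1/m}$. The constants
$C_1,C_2$ below depend only on $m$. At the pole $\nu$, substitute $u=R_\nu\zeta$
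and write $X=f_\nu(\zeta)+h_\nu(\zeta)$, where $f_\nu$ is the main term in
\eqref{ends}. For $\frac12<|\zeta|<3$ we have
\[
|f_\nu|\le C_1R,\qquad |h_\nu|\le C_1R^{-2}.
\]
Let $\Sigma$ be the Riemann sphere with the $m+3$ disjoint closed discs
$\{|u|\ge R_\nu\}$ about the poles removed. Then $X_*[\Sigma]$ is a sheet with
boundary $\sum_\nu(f_\nu+h_\nu)_*\sigma$, and $|X|\le2C_1R$ on $\Sigma$ by the
maximum principle.

Apply Lemma~\ref{glue} to each pair $f_\nu,h_\nu$, with $\rho=C_1R$ and
$t=R^{-3/2}$. We obtain sheets $W^\pm_\nu$ and $m+3$ sequences of maps, which we
merge into a single sequence $(\Phi_j)$. These maps are defined for
$|z|<R^{3/2}$, and
\begin{equation}\label{small}
\sum_j\Lip\Phi_j\le(m+3)C_0C_1R^{-1/2}.
\end{equation}
Now $f_{0*}\sigma-\gamma$ is the boundary of the annulus
$N_0=\{(u,1/u):1<|u|<R\}$, and $f_{b*}\sigma$ is the boundary of the disc
$N_b=\{(P(b),u):|u|<R\}$. Since $f_\infty$ is a function of $\zeta^m$, we have
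$f_{\infty*}\sigma=m\gamma'$ for a closed curve $\gamma'$ in the rim of
$W_\infty^-$. Therefore the finite sums of sheets
\[
G^+=X_*[\Sigma]+\sum_\nu W_\nu^+,\qquad G^-=N_0+\sum_bN_b+\sum_\nu W_\nu^-
\]
satisfy $\partial(G^+-G^-)=\gamma+m\gamma'-\sum_j\Phi_{j*}\gamma$. Put
$G=G^++(m-1)G^-$ and $\Gamma_G=\gamma'+\partial G^-$. Then $G$ is positive,
$\Gamma_G$ is an integral cycle, and
\begin{equation}\label{gadget}
\partial G=\gamma-\sum_j\Phi_{j*}\gamma+m\Gamma_G.
\end{equation}

The images of all these sheets lie in a ball of radius $C_2R$ about the origin.
Let $B$ be the concentric closed ball of radius $2C_2R$; it contains $\gamma$. We
now fix $R$ so large that $2C_2R<R^{3/2}$, that $C_2R\ge4C_0+2$, and that the sum
in \eqref{small} is at most $\frac14$. Since $\Phi_j$ sends $\gamma$ into
$\frac12B$ and $\Lip\Phi_j\le\frac14$, we have $\Phi_j(B)\subset B$.

\smallskip
\noindent\emph{Step 2: filling a hole modulo $m$.}
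For a word $I=(j_1,\dots,j_k)$ of length $|I|=k\ge0$, put
$\Phi_I=\Phi_{j_1}\circ\dots\circ\Phi_{j_k}:B\to B$; the empty word gives the
identity. We have $\sum_{|I|=k}\Lip\Phi_I\le4^{-k}$. Hence the series
\[
S_\gamma=\sum_I\Phi_{I*}G,\qquad \Gamma_\gamma=\sum_I\Phi_{I*}\Gamma_G
\]
converge absolutely in mass. By \eqref{gadget},
\[
\partial\sum_{|I|<k}\Phi_{I*}G
=\gamma-\sum_{|I|=k}\Phi_{I*}\gamma+m\sum_{|I|<k}\Phi_{I*}\Gamma_G,
\]
and the middle term has mass at most $4^{-k}\M(\gamma)$. Letting $k\to\infty$, we
see that $S_\gamma$ is a positive integral current of bidimension $(1,1)$
supported in $B$, that $\Gamma_\gamma$ is an integral cycle, and that
\begin{equation}\label{fill}
\partial S_\gamma=\gamma+m\Gamma_\gamma.
\end{equation}

\smallskip
\noindent\emph{Step 3: the cycle.}
For small $\tau>0$, apply Lemma~\ref{glue} with
\[
f(\zeta)=(\zeta,\tau^2),\qquad h=(0,-\tau^2),\qquad \rho=4,\qquad t=\tau.
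\]
Denote the resulting sheets by $W^\pm$ and the maps by $\Psi_j$. We take $\tau$
so small that $B\subset\{|z|<1/\tau\}$, $4C_0\tau\le\frac14$ and
$(4C_0\tau)^2\M(S_\gamma)<\pi$. As before, $\Psi_j(B)\subset B$. The discs
$\Delta_0=\{|z|<1,\ w=0\}$ and $\Delta_1=\{|z|<1,\ w=\tau^2\}$ have boundaries
$(f+h)_*\sigma$ and $f_*\sigma$. Put
\[
H=\Delta_0+W^++(m-1)(\Delta_1+W^-),\qquad \Gamma_H=\partial(\Delta_1+W^-).
\]
By \eqref{g1}, $\partial H=m\Gamma_H-\sum_j\Psi_{j*}\gamma$. By \eqref{fill},
assertion (a) holds for
\[
S=H+\sum_j\Psi_{j*}S_\gamma,\qquad \Gamma=\Gamma_H+\sum_j\Psi_{j*}\Gamma_\gamma.
\]
The sheets $W^\pm$ lie in $\{|z|\ge1\}$, so $\theta_H=1$ on $\Delta_0$. The
current $S-H$ has integer multiplicities, and by \eqref{g2} its mass is less than
$\pi$, which is the area of $\Delta_0$. Hence $\theta_S=1$ on a subset of
$\Delta_0$ of positive area. This proves (b).

\smallskip
\noindent\emph{Step 4: the supports.}
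Let $(\Theta_j)$ be an enumeration of all the maps $\Phi_j$ and $\Psi_j$, and let
$\lambda_j=\Lip\Theta_j$, so that $\sum\lambda_j\le\frac12$. For a word $I$,
define $\Theta_I$ as in Step 2 and let $\lambda_I$ be the product of the
corresponding $\lambda_j$. Let $\beta$ be the diameter of $B$. Let $Y_0$ be the
union of the images of the finitely many sheets of $G$ and $H$, and let
$L_0\subset Y_0$ be the union of their rims. Both are compact subsets of $B$, and
$L_0$ is a countable union of Lipschitz curves of finite total length. Let $Y$
and $L$ be the closures of $\bigcup_I\Theta_I(Y_0)$ and $\bigcup_I\Theta_I(L_0)$.
Then $\spt S\subset Y$ and $\spt\Gamma\subset L$.

Each $\Theta_j(B)$ meets $L_0$, and its diameter is at most $\lambda_j\beta$,
which tends to $0$. It follows that $L_0\cup\bigcup_j\Theta_j(L)$ is closed, and
therefore contains $L$. Likewise $Y\subset Y_0\cup\bigcup_j\Theta_j(Y)$.
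Iterating these inclusions, we get
\begin{equation}\label{supports}
L\subset\Lambda\cup\bigcup_I\Theta_I(L_0),\qquad
Y\subset\Lambda\cup\bigcup_I\Theta_I(Y_0),
\end{equation}
where $\Lambda=\bigcap_k\bigcup_{|I|=k}\Theta_I(B)$. Since
$\sum_{|I|=k}\lambda_I\le2^{-k}$, we have $\Ha^1(\Lambda)=0$, and $L$ is
$1$-rectifiable with $\Ha^1(L)<\infty$.

We claim that for $0<\delta<\beta$ the set $Y$ is covered by $O(\delta^{-2})$
sets of diameter at most $3\delta$. Call a word $I$ \emph{large} if
$\lambda_I\beta>\delta$. A word $J$ which is not large has an initial segment
$(I,j)$ such that $I$ is large and $(I,j)$ is not. Then $\Theta_J(Y_0)$ lies in
$\Theta_I(\Theta_j(B))$, which has diameter at most $\delta$ and meets
$\Theta_I(Y_0)$. On the other hand, $Y_0$ is a finite union of Lipschitz images
of bounded plane sets, so it is covered by $C\eta^{-2}$ sets of diameter at most
$\eta$ whenever $0<\eta<\beta$. For each large $I$ we take
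$\eta=\delta/\lambda_I$, and cover $\Theta_I(Y_0)$ by $C\lambda_I^2\delta^{-2}$
sets of diameter at most $\delta$. The closed $\delta$-neighborhoods of these
sets cover $Y$, and $\sum_I\lambda_I^2\le2$. This proves the claim, and with it
(c) for $p=1$.

\smallskip
\noindent\emph{Step 5: higher dimension.}
Let $S$ and $\Gamma$ be as above. The product $S^p=S\times\dots\times S$ is a
positive integral current of bidimension $(p,p)$ in $(\C^2)^p$. We have
$\partial S^p=m\Gamma'$, where $\Gamma'$ is the sum of the $p$ currents obtained
by replacing one factor $S$ by $\Gamma$. Thus $\spt\Gamma'$ lies in $p$ isometric
copies of $L\times Y^{p-1}$.

If a set $K$ is covered by $O(\delta^{-d})$ sets of diameter $\delta$ for all
small $\delta$, then $\Ha^{d+1}(E\times K)\le C\,\Ha^1(E)$ for every set $E$.
Indeed, one multiplies each member of a cover of $E$ by the members of a cover of
$K$ of the same diameter. By Step 4, this gives
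$\Ha^{2p-1}(L\times Y^{p-1})<\infty$ and $\Ha^{2p-1}(\Lambda\times Y^{p-1})=0$.
For $p\ge2$ it also gives $\Ha^{2p-2}(\Lambda\times c\times Y^{p-2})=0$ for every
compact Lipschitz curve $c$. In view of \eqref{supports}, $L\times Y^{p-1}$ is
therefore $(2p-1)$-rectifiable. The covering estimate also shows that
$\Ha^{2p}(Y^p)<\infty$.

For $a\in\C^p$ define $\pi_a:(\C^2)^p\to\C^{p+1}\subset\C^n$ by
\[
\pi_a(z_1,w_1,\dots,z_p,w_p)=(z_1,\dots,z_p,\ a_1w_1+\dots+a_pw_p).
\]
By Fubini's theorem we can choose $a$ so that $S^p$ has no mass on the set where
$\sum a_iw_i=0$ and $(w_1,\dots,w_p)\ne0$. The restriction of $\pi_{a*}S^p$ to
$\C^p\times\{0\}$ is then the image of the restriction of $S^p$ to
$\{w_1=\dots=w_p=0\}$. Its multiplicity is $\prod_i\theta_S(z_i,0)$, which equals
$1$ on a set of positive measure by Step 3. Hence $\pi_{a*}S^p$ and
$\pi_{a*}\Gamma'$ satisfy (a), (b) and (c).
\end{proof}

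It remains to prove Lemma~\ref{glue}. We need a cut-off function which is a sum
of simple fractions. Series with this behavior go back to Wolff \cite{W21} and
Denjoy \cite{D24}. We give a construction, since we also need the poles to be
well separated. We write $D(a,r)$ for the open disc of center $a$ and radius $r$.

\begin{Lem}\label{cutoff}
There are points $a_j\in A$, accumulating only at $\partial A$, and numbers
$c_j\in\C$ and $0<d_j<1$, with the following properties. The discs $D(a_j,2d_j)$
are pairwise disjoint and contained in $A$,
\[
\sum_jd_j<\infty,\qquad \kappa:=\sum_j|c_j|\,d_j^{-2}<\infty,
\]
and the function $\chi(\zeta)=\sum_jc_j/(\zeta-a_j)$ equals $1$ for $|\zeta|\le1$
and $0$ for $|\zeta|\ge2$.
\end{Lem}

\begin{proof}
For $k\ge1$ put $\eps_k=4^{-k}$, $n_k=8^k$ and
\[
K_k=\{|\zeta|\le1+\eps_k\}\cup\{|\zeta|\ge2-\eps_k\}.
\]
We define inductively functions $e_k$, holomorphic near $K_k$ and tending to $0$
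at infinity, and we write $\mu_k=\sup_{K_k}|e_k|$. Let $e_1$ be $1$ near the
bounded component of $K_1$ and $0$ near the other one. Given $e_k$, put
$r=1+\eps_k/2$ and $r'=2-\eps_k/2$. For $\zeta\in K_{k+1}$, Cauchy's formula says
that $e_k(\zeta)$ is the mean of
\[
g_\zeta(\xi)=\frac{\xi\,e_k(\xi)}{\xi-\zeta}
\]
over $|\xi|=r$, minus its mean over $|\xi|=r'$. Replace each mean by the average
over $n_k$ equally spaced points of the circle. This gives a rational function
$q_k(\zeta)$, which is a sum of $2n_k$ simple fractions with coefficients of
modulus at most $2\mu_k/n_k$. Put $e_{k+1}=e_k-q_k$.

Consider the two closed rings of points within $\eps_k/8$ of these circles. They
lie in $K_k$, at distance at least $\eps_k/8$ from $K_{k+1}$. On them $g_\zeta$
is holomorphic and $|g_\zeta|\le16\mu_k/\eps_k$. Hence, on either circle, the
$l$-th Fourier coefficient of $g_\zeta$ has modulus at most
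$16\mu_k\eps_k^{-1}e^{-|l|\eps_k/32}$. Only those $l$ which are non-zero
multiples of $n_k$ contribute to the difference between the mean and the average.
Since $n_k\eps_k=2^k$, we get
\[
\mu_{k+1}\le\frac{64\cdot4^k}{\exp(2^k/32)-1}\,\mu_k.
\]
So $\mu_k$ tends to $0$ faster than any geometric sequence, and $\sum_kq_k=e_1$
on $\{|\zeta|\le1\}\cup\{|\zeta|\ge2\}$.

Let $c_j/(\zeta-a_j)$ run through the simple fractions of $q_1,q_2,\dots$, and
put $d_j=64^{-k}$ for those of $q_k$. The discs $D(a_j,2d_j)$ lie in the rings
above, and all these rings are pairwise disjoint subsets of $A$. Points on the
same circle are at least $4/n_k$ apart. Hence the discs are disjoint. Finally,
$\sum d_j=2\sum_k8^{-k}$ and $\kappa\le4\sum_k64^{2k}\mu_k<\infty$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{glue}]
Here $C$ denotes absolute constants. With the notation of Lemma~\ref{cutoff}, put
\[
U=A\setminus\bigcup_j\overline{D(a_j,td_j)},\qquad F=f+\chi h.
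\]
For $\zeta,\zeta'\in\overline U$ we have $|\zeta-a_j|,|\zeta'-a_j|\ge td_j$, and
therefore
\[
|\chi(\zeta)|\le\kappa t^{-1},\qquad
|\chi(\zeta)-\chi(\zeta')|\le\kappa t^{-2}|\zeta-\zeta'|.
\]
Thus $F$ is Lipschitz on $\overline U$, holomorphic in $U$, and $|F|\le C\rho$.
So $W^+=F_*[U]$ is a sheet. We have $\partial[U]=\partial[A]-\sum_j\sigma_j$,
where $\sigma_j$ is the positively oriented boundary of $D(a_j,td_j)$. Since
$F=f+h$ for $|\zeta|=1$ and $F=f$ for $|\zeta|=2$,
\begin{equation}\label{holes}
\partial(W^+-W^-)=f_*\sigma-(f+h)_*\sigma-\sum_jF_*\sigma_j.
\end{equation}

Let $\chi_j$ be the series $\chi$ with its $j$-th term omitted. On $D(a_j,d_j)$
we have $|\zeta-a_i|\ge2d_i$ for $i\ne j$, so $|\chi_j|+|\chi_j'|\le\kappa$
there. On this disc
\[
f+\chi h=g_j+\frac{c_j\,h(a_j)}{\zeta-a_j},\qquad
g_j=f+\chi_jh+c_j\,\frac{h(\zeta)-h(a_j)}{\zeta-a_j}.
\]
The map $g_j$ is holomorphic on the disc, and $|g_j'|\le C\rho$ by Cauchy's
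estimates for $f'$, $h'$ and $h''$ on $A$. For $|z|<1/t$ define
\[
\Phi_j(z,w)=g_j(a_j+td_jz)+\frac{c_j\,w}{td_j}\,h(a_j).
\]
Then $\Phi_j(z,1/z)=F(a_j+td_jz)$ for $|z|=1$. Hence $\Phi_j(\gamma)$ lies in the
rim of $W^+$ and $\Phi_{j*}\gamma=F_*\sigma_j$, so that \eqref{holes} is
\eqref{g1}. Since $|c_j|\le\kappa d_j^2$,
\[
\Lip\Phi_j\le C\rho\,td_j+\frac{|c_j|}{td_j}\,t^2\rho\le Ct\rho\,d_j.
\]
Summing over $j$ gives \eqref{g2}.
\end{proof}

\begin{Thm}\label{main}
Let $1\le p<n$. Consider the integral $(2p-1)$-cycles in $\C^n$ which are
maximally complex, satisfy the moment condition and the linking condition, and
whose support is $(2p-1)$-rectifiable with finite $\Ha^{2p-1}$-measure.
\begin{enumerate}
\item[(i)] For every $m\ge2$ there is such a cycle $\Gamma$ with the following
property. If $k\ge1$ is divisible by $m$, then $k\Gamma$ bounds a positive
holomorphic chain. If it is not, then $k\Gamma$ is not the boundary of any
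locally rectifiable current of bidimension $(p,p)$.
\item[(ii)] There is such a cycle of which no non-zero multiple is the boundary
of a locally rectifiable current of bidimension $(p,p)$.
\end{enumerate}
In particular, none of these cycles bounds a holomorphic chain.
\end{Thm}

\begin{Rem}
Add a small copy of $\Gamma$ to a smooth cycle which bounds a holomorphic chain.
The sum is smooth outside a compact set of arbitrarily small
$\Ha^{2p-1}$-measure, and it does not bound one. So the singular set of measure
zero allowed in \cite{HL75} cannot be replaced by a set of small measure. The
theorem concerns integer multiplicities, as the results of \cite{HL75,D98,AW00}
do. Our cycles do bound chains with rational coefficients.
\end{Rem}

\begin{proof}
(i) Take $S$ and $\Gamma$ from Theorem~\ref{modm}. Since $\Gamma=\partial(S/m)$,
the cycle $\Gamma$ is maximally complex and satisfies the moment and linking
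conditions. By Proposition~\ref{structure}, $S$ is a positive holomorphic chain
outside $\spt\Gamma$. It has no mass on $\spt\Gamma$, which is $\Ha^{2p}$-null.
So $k\Gamma$ bounds the positive holomorphic chain $(k/m)S$ when $m$ divides $k$.

Conversely, let $\partial T=k\Gamma$, with $T$ locally rectifiable of bidimension
$(p,p)$. Then $\Xi=kS-mT$ has no boundary, and by Proposition~\ref{structure} it
is a holomorphic chain in $\C^n$. Each of its irreducible components is
unbounded, and $\Xi=-mT$ outside the compact set $\spt S$. Hence all the
coefficients of $\Xi$ are divisible by $m$. It follows that
$k\theta_S=\theta_\Xi+m\theta_T$ is divisible by $m$ almost everywhere. By
Theorem~\ref{modm}(b), $m$ divides $k$.

(ii) For each $m\ge2$ let $S_m$ and $\Gamma_m$ be given by Theorem~\ref{modm}.
After dilations and translations we may assume that the sets $\spt S_m$ lie in
pairwise disjoint closed balls, which avoid the origin and converge to it, and
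that
\[
\M(S_m)+\M(\Gamma_m)+\Ha^{2p-1}(\spt\Gamma_m)\le2^{-m}.
\]
Then $\Gamma=\sum_m\Gamma_m$ is an integral cycle with support in
$\{0\}\cup\bigcup_m\spt\Gamma_m$. It is the boundary of the positive current
$V=\sum_mS_m/m$, so it belongs to the class under consideration.

Let $\partial T=k\Gamma$, with $k$ an integer and $T$ as before, and put
$\Xi=kV-T$. This current has no boundary. Near each point other than the origin,
a positive integer multiple of it is locally rectifiable. By
Proposition~\ref{structure}, $\Xi$ is a holomorphic $p$-chain with rational
coefficients in $\C^n\setminus\{0\}$. By the Remmert--Stein theorem, the closure
of each of its irreducible components is a subvariety of $\C^n$ of dimension
$p\ge1$, and is therefore unbounded. Since $\Xi=-T$ outside a compact set, all
the coefficients of $\Xi$ are integers. So $kV=\Xi+T$ has integer multiplicities.
By Theorem~\ref{modm}(b), $k/m$ is an integer for every $m\ge2$. Thus $k=0$.
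\end{proof}

\begin{thebibliography}{HL75}

\bibitem[A86]{A86} H.~Alexander, \emph{The polynomial hull of a set of finite
linear measure in $\C^n$}, J. Analyse Math. \textbf{47} (1986), 238--242.

\bibitem[A97]{A97} H.~Alexander, \emph{Holomorphic chains and the support
hypothesis conjecture}, J. Amer. Math. Soc. \textbf{10} (1997), 123--138.

\bibitem[AW00]{AW00} H.~Alexander and J.~Wermer, \emph{Linking numbers and
boundaries of varieties}, Ann. of Math. \textbf{151} (2000), 125--150.

\bibitem[D24]{D24} A.~Denjoy, \emph{Sur les s\'eries de fractions rationnelles},
Bull. Soc. Math. France \textbf{52} (1924), 418--434.

\bibitem[D98]{D98} T.-C.~Dinh, \emph{Enveloppe polynomiale d'un compact de
longueur finie et cha\^{\i}nes holomorphes \`a bord rectifiable}, Acta Math.
\textbf{180} (1998), 31--67.

\bibitem[F69]{F69} H.~Federer, \emph{Geometric Measure Theory}, Springer-Verlag,
New York, 1969.

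\bibitem[HL75]{HL75} F.~R.~Harvey and H.~B.~Lawson, Jr., \emph{On boundaries of
complex analytic varieties, I}, Ann. of Math. \textbf{102} (1975), 223--290.

\bibitem[HL06]{HL06} F.~R.~Harvey and H.~B.~Lawson, Jr., \emph{Remarks on the
Alexander--Wermer theorem for curves}, arXiv:math/0610611.

\bibitem[HS74]{HS74} F.~R.~Harvey and B.~Shiffman, \emph{A characterization of
holomorphic chains}, Ann. of Math. \textbf{99} (1974), 553--587.

\bibitem[K71]{K71} J.~R.~King, \emph{The currents defined by analytic varieties},
Acta Math. \textbf{127} (1971), 185--220.

\bibitem[L95]{L95} M.~G.~Lawrence, \emph{Polynomial hulls of rectifiable curves},
Amer. J. Math. \textbf{117} (1995), 405--417.

\bibitem[M84]{M84} F.~Morgan, \emph{Area-minimizing currents bounded by higher
multiples of curves}, Rend. Circ. Mat. Palermo (2) \textbf{33} (1984), 37--46.

\bibitem[TY19]{TY19} J.-H.~Teh and C.-J.~Yang, \emph{A characterization of real
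holomorphic chains and applications in representing homology classes by algebraic
cycles}, arXiv:1901.04152.

\bibitem[W84]{W84} B.~White, \emph{The least area bounded by multiples of a
curve}, Proc. Amer. Math. Soc. \textbf{90} (1984), 230--232.

\bibitem[W21]{W21} J.~Wolff, \emph{Sur les s\'eries $\sum A_k/(z-\alpha_k)$},
C. R. Acad. Sci. Paris \textbf{173} (1921), 1327--1328.

\bibitem[Y63]{Y63} L.~C.~Young, \emph{Some extremal questions for simplicial
complexes. V. The relative area of a Klein bottle}, Rend. Circ. Mat. Palermo (2)
\textbf{12} (1963), 257--274.

\end{thebibliography}
\end{document}
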